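\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{On Counterexamples to the Hughes Conjecture for All Primes $p\geq5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\aug}{\mathfrak a}

\begin{document}

\begin{abstract}
For every prime $p\geq5$ we construct a finite $p$-group whose Hughes subgroup
is nontrivial and has index $p^2$. Hence the Hughes conjecture holds only for
$p=2$ and $p=3$.
\end{abstract}
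\maketitle

\section{Introduction}

The subject of this paper is a question about elements of prime order, asked by
D.~R.~Hughes in 1957. Part of our argument uses the kernels of projections of free
groups. J.~Wu \cite{Wu} described these kernels by iterated commutators in order
to exhibit homotopy groups as centers of groups.

\begin{definition}
Let $p$ be a prime. The {\bf Hughes subgroup} $H_p(G)$ of a group $G$ is the
subgroup generated by all $x\in G$ with $x^p\neq1$. The {\bf Hughes conjecture}
for $p$ \cite{Hu2} states that $H_p(G)$ is always trivial or of index at most $p$.
\end{definition}

Counterexamples were known for $5\leq p\leq19$ and were expected to exist for all
larger primes \cite{HV}. We confirm this by one construction, which works for all
$p\geq5$ and can be checked by hand.

\begin{theorem}\label{A}
For every prime $p\geq5$ there is a finite $p$-group $G$ such that
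$$H_p(G)\neq1\quad\text{and}\quad |G:H_p(G)|=p^2.$$
The group $G$ has three generators, nilpotency class $2p-1$ and derived length at
most $4$.
\end{theorem}

\begin{notations}
We write $\Gamma^kG$ for the lower central series, with $\Gamma^1G=G$, and
$L(G)=\bigoplus_k\Gamma^kG/\Gamma^{k+1}G$ for the associated Lie ring. The
{\bf Engel identity} is the left normed identity $[x,y,\dots,y]=0$ with $p-1$
copies of $y$. Throughout, $F$ is the free group on $a$ and $b$, and $\aug$ is the
augmentation ideal of $\Z F$. The image of $g\in F$ in $F/[F,F]=\Z^2$ is $\bar g$.
We put $\delta(g)=1$ if $\bar g\in p\Z^2$, and $\delta(g)=0$ otherwise.
\end{notations}

The Lie ring of a group of exponent $p$ has characteristic $p$ and satisfies the
Engel identity. The groups of Theorem \ref{A} show that for $p\geq5$ these two
identities never account for all of its relations.

\begin{theorem}\label{B}
For every prime $p\geq5$ there is a multilinear Lie identity of degree $2p-1$ which
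holds in $L(K)$ for all groups $K$ of exponent $p$, and which is not a consequence
of $px=0$ and the Engel identity.
\end{theorem}

Both theorems come from the following fact about the free group of rank two.

\begin{theorem}\label{C}
For every prime $p\geq5$ there is a function $f:F\to\Fp$ such that
$$\sum_{t=0}^{p-1}f(ug^t)=1-\delta(g)\qquad\text{for all }u,g\in F.$$
It factors through $F/\Gamma^8F$, and its linear extension to $\Z F$ vanishes on
$\aug^{2p-1}$.
\end{theorem}

In \cite[Sections 3 and 4]{Wu}, Wu reads the kernel of a
projection, or an intersection of such kernels, from the letters occurring in
iterated commutators. With two letters, every nontrivial commutator contains both
of them, in whichever basis it is written. In \cite{Wu} this is why $[a,b]$ is a
cycle; it represents the Hopf class. Our degree bound resembles a linear form of this observation,
taken in all directions of the plane at once. Every $g\in F$ lies in the kernel of a
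projection along its own direction. This halves the degree in $t$ of
$\psi(ug^t)$ when $\psi$ is an $SL_2$-invariant combination of Magnus coefficients,
and the leading coefficient then involves only the commutators $[a,b,\dots,b]$.
The remaining work is to find an invariant with the right leading coefficient.
Wu's theorem for $n$ letters then gives the class of $G$ and the identity in
Theorem \ref{B}.

The conjecture is true for $p=2$ by Hughes \cite{Hu1} and for $p=3$ by Straus and
Szekeres \cite{SS}. So the problem is now decided for every prime.

\begin{corollary}
The Hughes conjecture holds for the prime $p$ if and only if $p\leq3$.
\end{corollary}

Hughes and Thompson \cite{HT} proved the conjecture for finite groups which are not
$p$-groups. Hogan and Kappe \cite{HK} proved it for finite metabelian $p$-groups,
and Macdonald \cite{Ma} for finite $p$-groups of class at most $2p-2$. Thus the class
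in Theorem \ref{A} is the least possible. The first counterexample, for $p=5$, is due
to Wall \cite{Wa1}. Wall \cite{Wa2} also discovered that there is a Lie relation in
degree $2p-1$; see \cite{VL} for the general theory of such relations. His work and
that of Khukhro \cite{Kh} tied the Hughes conjecture to the question whether this
relation follows from the Engel identity, and gave counterexamples for $p=5,7,11$.
Havas and Vaughan-Lee \cite{HV} added $p=13,17,19$. For $p\geq7$ those results rest
on machine computations, one prime at a time. To our knowledge, Theorems \ref{A} and
\ref{B} were open for every $p\geq23$. We do not decide whether the index can
exceed $p^2$.

Section 2 treats kernels of projections and obtains the leading coefficient of
$\psi(ug^t)$ from a polynomial that we call the symbol of $\psi$. Section 3 computes
the symbols of eight invariants. In Section 4 we prove Theorems \ref{C} and \ref{A},
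which reappear there as Theorems \ref{C2} and \ref{A2}. Section 5 contains the
application to Lie rings; Theorem \ref{B} reappears there as Theorem \ref{B2}.

\section{Kernels of Projections}

We first consider projections on $n$ letters and then on two letters. Let $F_n$ be
the free group on $x_1,\dots,x_n$. Let $\pi_i$ be the endomorphism which sends $x_i$
to $1$ and fixes the other generators.

\begin{theorem}[{\cite[Theorem 4.3]{Wu}}]\label{wu}
The group $\bigcap_{i=1}^n\operatorname{Ker}\pi_i$ is generated by the commutators
$[x_{i_1}^{\pm1},\dots,x_{i_t}^{\pm1}]$, with any bracketing, such that
$\{i_1,\dots,i_t\}=\{1,\dots,n\}$.
\end{theorem}

To produce elements of this intersection we use a device of Higman \cite{Hi}. Put
$\nu_i(w)=w\,\pi_i(w)^{-1}$ and
$$r_n=\nu_n\cdots\nu_1\big((x_1\cdots x_n)^p\big).$$
For $U\subseteq\{1,\dots,n\}$ let $x_U$ be the product of the $x_i$ with $i\in U$, in
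increasing order.

\begin{lemma}\label{rn}
{\rm(1)} The word $r_n$ is the product, in some order, of the $2^n$ elements
$(x_U^p)^{\epsilon(U)}$, where $\epsilon(U)=(-1)^{n-|U|}$.

{\rm(2)} There is a multilinear Lie polynomial $\rho_n$ over $\Z$ with the following
property. If $K$ is a group, $g_i\in\Gamma^{k_i}K$ and $k=k_1+\dots+k_n$, then
$r_n(g_1,\dots,g_n)$ lies in $\Gamma^kK$. Its class in $\Gamma^kK/\Gamma^{k+1}K$ is
the value of $\rho_n$ on the classes $g_i\Gamma^{k_i+1}K$.
\end{lemma}

\begin{proof}
Expanding the $\nu_i$ one at a time gives (1). We have $\pi_i\nu_i(w)=1$ and
$\pi_i\nu_j=\nu_j\pi_i$, so every $\pi_i$ kills $r_n$. By Theorem \ref{wu}, $r_n$ is a
product of commutators containing all the letters, and of their inverses. Under
$x_i\mapsto g_i$ the commutators of weight greater than $n$ go into $\Gamma^{k+1}K$.
The others contain each letter exactly once. The signed sum of the corresponding
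Lie monomials is $\rho_n$.
\end{proof}

Now let $R=\R\langle\langle A,B\rangle\rangle$ be the ring of power series in two
noncommuting letters. Let $J^k$ be the ideal of series all of whose words contain
$A$ at least $k$ times. Thus $J=J^1$ is the kernel of the projection $A\mapsto0$. Put
$$A_0=A,\qquad A_{j+1}=BA_j-A_jB.$$
These elements correspond to the iterated commutators which freely generate the
kernel of $F(a,b)\to F(b)$ in \cite[Proposition 3.4]{Wu}. We need only the following
part of the Lie version of that statement, which is known as Lazard elimination.

\begin{lemma}\label{elim}
Let $X\in R$ be a Lie series whose linear term is $y_0A$. Then $X\in J$, and
$X\equiv\sum_{j\geq0}y_jA_j$ modulo $J^2$ for some $y_1,y_2,\ldots\in\R$.
\end{lemma}

\begin{proof}
The only nonzero Lie monomial without $A$ is $B$. A nonzero Lie monomial containing
$A$ exactly once is $\pm A_j$ for some $j$.
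\end{proof}

To be able to change the direction of the projection, we enlarge $F$. A {\bf path}
is a polygonal path in the $(x,y)$-plane, taken up to translation. Paths are
multiplied by concatenation, and $\bar\gamma$ is the displacement of $\gamma$. If the
edge vectors of $\gamma$ are $(s_1,t_1),\dots,(s_l,t_l)$, put
$$S(\gamma)=e^{s_1A+t_1B}\cdots e^{s_lA+t_lB}\in R.$$
By the Campbell--Hausdorff formula, $\log S(\gamma)$ is a Lie series. Its linear term
is $sA+tB$, where $\bar\gamma=(s,t)$. We regard words in $a$ and $b$ as paths with
edges $\pm(1,0)$ and $\pm(0,1)$. Then $S$ restricts to the homomorphism on $F$ with
$S(a)=e^A$ and $S(b)=e^B$.

The coefficients of $S(\gamma)$ are Chen's iterated integrals \cite{Ch}. Write
$S_\omega$ for the coefficient of a word $\omega$, and $\gamma_\tau$ for the part of
$\gamma$ traversed by time $\tau$. Then
\begin{equation}\label{chen}
S_{\omega A}(\gamma)=\int_\gamma S_\omega(\gamma_\tau)\,dx,\qquad
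S_{\omega B}(\gamma)=\int_\gamma S_\omega(\gamma_\tau)\,dy.
\end{equation}
Also $S_\omega S_{\omega'}$ is the sum of the $S_{\omega''}$ over all shuffles
$\omega''$ of $\omega$ and $\omega'$ \cite{Re}.

\begin{definition}
A {\bf function of type $(r,s)$} is a $\Z[1/6]$-linear combination $\psi$ of the
coefficients of words with $r$ letters $A$ and $s$ letters $B$. It is a linear form
on $R$, and we write $\psi(\gamma)$ for $\psi(S(\gamma))$. An {\bf invariant of degree
$m$} is a function of type $(m,m)$ such that $\psi(T\gamma)=\psi(\gamma)$ for all paths
$\gamma$ and all $T\in SL_2(\R)$.
\end{definition}

Products of such functions are taken pointwise on paths, that is, by the shuffle
formula. Types add under multiplication. Invariants of this kind have been studied
for other purposes; see for example \cite{DR}.

\begin{definition}
Put $\mu_0=1$. The {\bf symbol} of an invariant $\psi$ is the polynomial
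$$\sigma(\psi)=\psi\Big(e^{hB}\exp\Big(2\sum_{j\geq0}\frac{\mu_j}{j!}A_j\Big)e^{hB}\Big)
\in\Q[h,\mu_1,\mu_2,\dots].$$
\end{definition}

Give $h$ degree $1$ and $\mu_j$ degree $j$. Counting the letters $B$ shows that
$\sigma(\psi)$ is homogeneous of the same degree as $\psi$.

\begin{proposition}\label{lead}
Let $\psi$ be an invariant of degree $m\geq1$ with $\sigma(\psi)=h^m$, and let $u$ and
$g$ be paths. Then $\psi(ug^t)$ is a polynomial of degree at most $m$ in
$t=0,1,2,\dots$, and its coefficient of $t^m$ is
$\big(\det(\bar g,\bar u)/4\big)^m$.
\end{proposition}

\begin{proof}
We first show that, for all $\beta\in\R$ and all $Y=\sum_jy_jA_j$,
\begin{equation}\label{top}
\frac1{m!}\,\psi(e^{\beta B}Y^m)=(y_0\beta/4)^m.
\end{equation}
The left side equals $\psi(e^{\beta B}e^Y)$, since $\psi$ sees only words with $m$
letters $A$. Suppose that $y_0=2$. Put $h=\beta/2$ and $Y'=e^{hB}Ye^{-hB}$. Then $Y'$
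is again a series $\sum y'_jA_j$ with $y'_0=2$, and
$e^{\beta B}e^Y=e^{hB}e^{Y'}e^{hB}$. The hypothesis on the symbol gives
\eqref{top} in this case. For fixed $\beta$, both sides of \eqref{top} are homogeneous
polynomials of degree $m$ in $y_0,\dots,y_m$. They therefore agree for all $y_0$,
including $y_0=0$.

A rotation applied to $u$ and $g$ changes neither $\psi(ug^t)$ nor the determinant.
So we may assume that $\bar g=(y_0,0)$. By Lemma \ref{elim}, $X=\log S(g)$ lies in $J$
and is congruent to some $Y=\sum y_jA_j$ modulo $J^2$. Let $\beta$ be the second
coordinate of $\bar u$. Then $S(u)\equiv e^{\beta B}$ modulo $J$, and
$\det(\bar g,\bar u)=y_0\beta$. We have
$$\psi(ug^t)=\sum_{k\geq0}\frac{t^k}{k!}\,\psi\big(S(u)X^k\big).$$
The terms with $k>m$ are zero because $\psi$ vanishes on $J^{m+1}$. Moreover
$S(u)X^m\equiv e^{\beta B}Y^m$ modulo $J^{m+1}$, so \eqref{top} gives the coefficient
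of $t^m$.
\end{proof}

\section{Symbols of Certain Invariants of Paths}

Our aim here is to show that $h^m$ is a symbol for every even $m\geq4$. We compute
symbols as limits over rapidly oscillating paths.

Fix $h\in\R$ and a path $\kappa$ from $(0,0)$ to $(1,0)$, and set
$\mu_j=\int_\kappa y^j\,dx$. Define a path $\gamma^{(n)}$ as follows. It goes vertically
from $(-1,-h)$ to $(-1,0)$. It then follows $n$ copies of $\kappa$, each scaled by
$2/n$ in the $x$-direction. Finally it goes vertically from $(1,0)$ to $(1,h)$.
Let $I$ be the primitive of $y\,dx$ along $\gamma^{(n)}$ with initial value $-\mu_1$. Its
final value is $\mu_1$. Let $E$ be the linear form on $\R[x,y]$ given by
$$E(x^iy^j)=\frac{\mu_j}2\int_{-1}^1x^i\,dx.$$

\begin{lemma}\label{limit}
As $n\to\infty$:

{\rm(1)} $\psi(\gamma^{(n)})\to\sigma(\psi)(h,\mu_1,\mu_2,\dots)$ for every invariant
$\psi$;

{\rm(2)} $\frac12\int_{\gamma^{(n)}}Q(x,y,I)\,dx\to E\big(Q(x,y,\mu_1x)\big)$ for every
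polynomial $Q$.
\end{lemma}

\begin{proof}
The path $\kappa$ begins and ends at height $0$. So $S(\kappa)-1\in J$, and
\eqref{chen} gives
$$\log S(\kappa)\equiv S(\kappa)-1\equiv\int_\kappa e^{yB}Ae^{-yB}\,dx
=\sum_j\frac{\mu_j}{j!}A_j\pmod{J^2}.$$
Passing to the $n$ scaled copies multiplies the part of the logarithm with $k$
letters $A$ by $n(2/n)^k$. This factor is $2$ for $k=1$ and tends to $0$ for $k\geq2$,
which proves (1).

The two vertical edges at the ends contribute nothing to the integral in (2). On the
copy of $\kappa$ starting at $(s,0)$ we have $x=s+O(1/n)$ and $I=\mu_1s+O(1/n)$.
There $y$ is bounded, and the total variation of $x$ is $O(1/n)$. The integral over
this copy is therefore
$$\frac2n\int_\kappa Q(s,y,\mu_1s)\,dx+O(1/n^2),$$
uniformly in $s$. Adding over the copies gives a Riemann sum for
$2E(Q(x,y,\mu_1x))$.
\end{proof}

For any $N$, all real values of $\mu_1,\dots,\mu_N$ occur. Indeed, let $\kappa$ consist
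of horizontal edges of signed lengths $l_0,\dots,l_N$ at heights $0,\dots,N$, joined by
vertical edges. The equations $\sum_il_i\,i^j=\mu_j$ for $0\leq j\leq N$ form a
Vandermonde system. Hence the limits in Lemma \ref{limit}(1) determine
$\sigma(\psi)$. It also follows that $\sigma(\psi\psi')=\sigma(\psi)\sigma(\psi')$.

\begin{definition}\label{inv}
Translate a path $\gamma$ so that it runs from $-v$ to $v$, where $v=\bar\gamma/2$.
Let $z=(x,y)$ be the moving point, and put
$$\alpha=y\,dx-x\,dy,\qquad\Delta=\det(v,z).$$
Let $q$ be the primitive of $\alpha$ along $\gamma$ whose values at the two ends add up
to zero. Define
\begin{align*}
d_k&=\frac k2\int_\gamma\Delta^{k-1}\alpha,&
D&=\int_\gamma x^2\alpha\int_\gamma y^2\alpha-\Big(\int_\gamma xy\,\alpha\Big)^2,\\
w_j&=\frac12\int_\gamma q^j\,dz\in\R^2,& w_{ij}&=\det(w_i,w_j).
\end{align*}
\end{definition}

The values of $z$ and $q$ at time $\tau$ are polynomials over $\Z[1/2]$ in the
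coefficients of $S(\gamma_\tau)$ and $S(\gamma)$. By \eqref{chen} and the shuffle
formula, $\int x^iy^j\alpha$ is a function of type $(i+1,j+1)$, and the coordinates of
$w_j$ have types $(j+1,j)$ and $(j,j+1)$. The group $SL_2(\R)$ preserves $\alpha$, $q$
and $\Delta$. It acts on $w_j$ as on a vector, and on the matrix of the three integrals
in $D$ by congruence. Thus $d_k$, $D$ and $w_{ij}$ are invariants of degrees $k$, $4$
and $i+j+1$.

\begin{lemma}\label{dk}
We have $\sigma(D)=\frac{64}9\mu_1\mu_3$ and
\begin{align*}
\sigma(d_1)&=2\mu_1,&\sigma(d_2)&=3\mu_2+h^2,\\
\sigma(d_3)&=4\mu_3+4h^2\mu_1,&\sigma(d_4)&=5\mu_4+10h^2\mu_2+h^4.
\end{align*}
\end{lemma}

\begin{proof}
On $\gamma^{(n)}$ we have $v=(1,h)$, $\Delta=y-hx$ and $\alpha=\Delta\,dx-x\,d\Delta$.
Since $\Delta$ vanishes at both ends, integration by parts gives
$d_k=\frac{k+1}2\int\Delta^k\,dx$. By Lemma \ref{limit},
$\sigma(d_k)=(k+1)E\big((y-hx)^k\big)$. Next,
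\begin{gather*}
x^2\alpha=4x^2y\,dx-d(x^3y),\qquad xy\,\alpha=2xy^2\,dx-\tfrac12d(x^2y^2),\\
y^2\alpha=\tfrac43y^3\,dx-\tfrac13d(xy^3).
\end{gather*}
The exact terms integrate to zero because the endpoints are $\pm v$. So the three
integrals tend to $\frac83\mu_1$, $0$ and $\frac83\mu_3$.
\end{proof}

\begin{lemma}\label{wj}
On $\gamma^{(n)}$ the vectors $w_j$ have the following limits:
\begin{align*}
w_0&\to(1,\ h),\\
w_1&\to\big(h,\ \tfrac12h^2-\tfrac32\mu_2\big),\\
w_2&\to\big(h^2+\tfrac13\mu_2,\ \tfrac13h^3-3h\mu_2+4h\mu_1^2\big),\\
w_3&\to\big(h^3+h\mu_2,\ \tfrac14h^4-\tfrac92h^2\mu_2-\tfrac5{12}\mu_4
+6\mu_1^2(h^2-\mu_2)+\tfrac83\mu_1\mu_3\big).
\end{align*}
\end{lemma}

\begin{proof}
Clearly $w_0=v$, so let $j\geq1$. Put $\lambda=2\mu_1$. On $\gamma^{(n)}$ we have
$q=h+2I-xy$, since this function has differential $\alpha$ and end values $-\lambda$ and
$\lambda$. By Lemma \ref{limit}(2), the first coordinate of $w_j$ tends to
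$E\big((h+x(\lambda-y))^j\big)$. The odd powers of $x$ contribute nothing, and
$E\big(x^2(\lambda-y)^2\big)=\mu_2/3$. This gives the first coordinates.

The second coordinate is an integral against $dy$, which we must convert before
applying Lemma \ref{limit}(2). Put $\Theta=\int_0^y(h+2I-xs)^j\,ds$. As $dI=y\,dx$, we
have
$$d\Theta=q^j\,dy+j\Big(\int_0^y(2y-s)(h+2I-xs)^{j-1}ds\Big)dx$$
along the path. At the ends, $(x,y,I)=\pm(1,h,\mu_1)$. So the second coordinate of
$w_j$ tends to
$$\frac12\int_0^h\big((s+\lambda)^j+(s-\lambda)^j\big)ds
-jE\Big(\int_0^y(2y-s)\big(h+x(\lambda-s)\big)^{j-1}ds\Big).$$
For $i=0,1,2$ the integral $\int_0^y(2y-s)s^i\,ds$ equals $\frac32y^2$, $\frac23y^3$ and
$\frac5{12}y^4$. Hence the limits for $j=1,2,3$ are
\begin{gather*}
\tfrac12h^2-\tfrac32\mu_2,\qquad\tfrac13h^3+\lambda^2h-3h\mu_2,\\
\tfrac14h^4+\tfrac32\lambda^2h^2-\tfrac92h^2\mu_2
-\big(\tfrac32\lambda^2\mu_2-\tfrac43\lambda\mu_3+\tfrac5{12}\mu_4\big).
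\end{gather*}
It remains to substitute $\lambda=2\mu_1$.
\end{proof}

\begin{theorem}\label{hm}
For every even $m\geq4$ there is an invariant $\psi$ of degree $m$ with
$\sigma(\psi)=h^m$. It can be chosen so that $\psi(\gamma)$ depends only on the
coefficients in $S(\gamma)$ of words of length at most $7$.
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the graded $\Z[1/6]$-algebra generated by the symbols of
\begin{equation}\label{eight}
d_1,\ d_2,\ d_3,\ d_4,\ D,\ w_{02},\ w_{03},\ w_{12}.
\end{equation}
By Lemma \ref{dk} it contains $\mu_1$, $3\mu_2+h^2$, $\mu_3+h^2\mu_1$ and $\mu_1\mu_3$.
So it also contains
$$h^2\mu_1^2=\mu_1(\mu_3+h^2\mu_1)-\mu_1\mu_3,\qquad
\mu_1^2\mu_2=\tfrac13\big(\mu_1^2(3\mu_2+h^2)-h^2\mu_1^2\big).$$
Taking determinants in Lemma \ref{wj}, we find
\begin{align*}
\sigma(w_{02})&=-\tfrac23h\,(h^2+5\mu_2-6\mu_1^2),\\
\sigma(w_{03})&=-\tfrac34h^4-\tfrac{11}2h^2\mu_2-\tfrac5{12}\mu_4
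+6\mu_1^2(h^2-\mu_2)+\tfrac83\mu_1\mu_3,\\
\sigma(w_{12})&=-\tfrac16h^4-\tfrac53h^2\mu_2+\tfrac12\mu_2^2+4h^2\mu_1^2.
\end{align*}
Therefore
\begin{align*}
\sigma(12w_{03}+d_4)&=-8(h^4+7h^2\mu_2)+72\mu_1^2(h^2-\mu_2)+32\mu_1\mu_3,\\
\sigma(18w_{12}-d_2^2)&=-4(h^4+9h^2\mu_2)+72h^2\mu_1^2.
\end{align*}
Thus $\mathcal S$ contains $h^4+7h^2\mu_2$ and $h^4+9h^2\mu_2$. Since $2$ is invertible,
it contains $h^2\mu_2$ and $h^4$.

Now put $\ell=\frac53(3\mu_2+h^2)-6\mu_1^2$. By what we have shown, both $\ell$ and
$h^2\ell$ lie in $\mathcal S$. The identity
$$\tfrac94\,\sigma(w_{02})^2=h^2\big(\ell-\tfrac23h^2\big)^2
=\tfrac49h^6-\tfrac43h^4\ell+(h^2\ell)\,\ell$$
shows that $h^6\in\mathcal S$.

Every even $m\geq4$ is a sum of fours and sixes, so $h^m\in\mathcal S$. Hence $h^m$ is the
symbol of a weighted homogeneous polynomial $\psi$ over $\Z[1/6]$ in the invariants
\eqref{eight}. These are polynomials in the coordinates of $w_0,\dots,w_3$ and in the
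integrals $\int x^iy^j\alpha$ with $i+j\leq3$. The latter involve only words of length at
most $7$.
\end{proof}

\section{On the Hughes Subgroup}

From now on $p\geq5$ is a prime. We reduce the invariant of degree $p-1$ modulo $p$ and
use it to build the group.

\begin{theorem}[Theorem \ref{C}]\label{C2}
There is a function $f:F\to\Fp$ which factors through $F/\Gamma^8F$, whose linear
extension vanishes on $\aug^{2p-1}$, and which satisfies
$$\sum_{t=0}^{p-1}f(ug^t)=1-\delta(g)\qquad\text{for all }u,g\in F.$$
\end{theorem}

\begin{proof}
Let $\psi$ be given by Theorem \ref{hm} with $m=p-1$. For $u\in F$ the series $S(u)$ is
a product of factors $e^{\pm A}$ and $e^{\pm B}$. Consider a word containing each letter
$p-1$ times. Its coefficient in $S(u)$ is a sum of products of numbers $\pm1/k!$ with
$k<p$. Since $6$ is prime to $p$, the function $\psi$ takes $p$-integral values on $F$.
Let $\psi_p:F\to\Fp$ be its reduction.

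The $(p-1)$-st difference of a polynomial of degree at most $p-1$ is $(p-1)!$ times its
coefficient of $t^{p-1}$. So Proposition \ref{lead} gives
$$\sum_{t=0}^{p-1}(-1)^t\binom{p-1}t\psi(ug^t)
=(p-1)!\,\big(\det(\bar g,\bar u)/4\big)^{p-1}.$$
Modulo $p$ we have $(-1)^t\binom{p-1}t\equiv1$, $(p-1)!\equiv-1$ and $4^{p-1}\equiv1$.
Hence, in $\Fp$,
\begin{equation}\label{sumpsi}
\sum_{t=0}^{p-1}\psi_p(ug^t)=-\det(\bar g,\bar u)^{p-1}.
\end{equation}
We also have, in $\Fp$,
\begin{equation}\label{sumdelta}
\sum_{t=0}^{p-1}\delta(ug^t)=1-\delta(g)-\det(\bar g,\bar u)^{p-1}.
\end{equation}
Indeed, both sides are zero if $\delta(g)=1$. If $\delta(g)=0$, the points
$\bar u+t\bar g$ form a line in $\Fp^2$, and this line contains the origin exactly when
the determinant is zero modulo $p$.

By \eqref{sumpsi} and \eqref{sumdelta}, the function $f=\delta-\psi_p$ has the required
sums. To check its other properties, note that $S$ maps $\aug^k$ to series with no words
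of length less than $k$, and that $\Gamma^kF\subseteq1+\aug^k$. So $\psi$ factors through
$F/\Gamma^8F$. Being of type $(p-1,p-1)$, it vanishes on $\aug^{2p-1}$. The function
$\delta$ is given modulo $p$ by the polynomial $(1-x^{p-1})(1-y^{p-1})$ on $\Z^2$. This has
degree $2p-2$, so $\delta$ also vanishes on $\aug^{2p-1}$ modulo $p$.
\end{proof}

\begin{remark}
No such function factors through $\Fp^2$. Summing over a family of $p$ parallel lines
would show that its values add up to $0$. Summing over the $p+1$ lines through the origin
would show that they add up to $1$.
\end{remark}

For $g\in F$ put $N_g=1+g+\dots+g^{p-1}\in\Z F$. As is usual in this subject, we control
the orders of elements in a split extension by means of these operators.

\begin{lemma}\label{module}
There are a finite $\Z F$-module $M$, generated by one element $c$ of order $p^2$, and an
$F$-invariant homomorphism $\varepsilon:M\to\Fp$ with $\varepsilon(c)=1$, such that:

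{\rm(1)} $N_g\theta=\delta(g)\,\varepsilon(\theta)\,pc$ for all $g\in F$ and $\theta\in M$;

{\rm(2)} $F$ fixes $pc$, the group $\Gamma^8F$ acts trivially on $M$, and
$\aug^{2p-1}M=0$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the module of all functions $F\to\Fp$, with the left action
$(g\phi)(u)=\phi(ug)$. Let $\mathbf1$ be the constant function. Let $F$ act trivially on
$\Z/p^2$, and put
$$W=(\mathcal F\oplus\Z/p^2)\big/\langle(\mathbf1,p)\rangle.$$
Let $c\in W$ be the class of $(f,1)$, with $f$ as in Theorem \ref{C2}, and let
$M=\Z F\cdot c$. Let $\varepsilon$ be the second coordinate modulo $p$. The element
$(0,p)$ is not a multiple of $(\mathbf1,p)$, so its class $pc$ is nonzero. This class is
fixed by $F$, and $p\theta=\varepsilon(\theta)\,pc$ for all $\theta\in M$. The rest of (2)
follows from Theorem \ref{C2}. In particular $M$ is a quotient of
$\Z F/(p^2\Z F+\aug^{2p-1})$, which is finite.

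Theorem \ref{C2} says that $N_gf=(1-\delta(g))\mathbf1$. So $N_gc$ is the class of
$(\mathbf1,p)$ if $\delta(g)=0$, and the class of $(0,p)$ if $\delta(g)=1$. In both cases
$N_gc=\delta(g)\,pc$. For $u\in F$ it follows that
$$N_g\,uc=u\,N_{u^{-1}gu}\,c=\delta(g)\,pc.$$
The elements $uc$ span $M$ and satisfy $\varepsilon(uc)=1$. This proves (1).
\end{proof}

Let $P$ be the image of $F$ in $\operatorname{Aut}(M)$. By Lemma \ref{module}, the element
$g^p-1=(g-1)N_g$ annihilates $M$ for every $g\in F$. So $P$ has exponent $p$, and
$$G=M\rtimes P$$
is a finite $p$-group. It is generated by $c$ and the images of $a$ and $b$.

If $g$ acts trivially on $M$, then $N_gc=pc\neq0$, and so $\delta(g)=1$. Thus the map
$g\mapsto\bar g\bmod p$ factors through $P$. We obtain a surjective homomorphism
$$\xi:G\to\Fp^3,\qquad\xi(\theta,g)=(\bar g\bmod p,\ \varepsilon(\theta)),$$
which sends $a,b,c$ to the standard basis. Let $\zeta=(pc,1)$, a central element of order
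$p$. Since $(\theta,g)^p=(N_g\theta,1)$, Lemma \ref{module}(1) gives
\begin{equation}\label{power}
x^p=\zeta^{\Phi(\xi(x))}\quad(x\in G),\qquad
\Phi(s_1,s_2,s_3)=(1-s_1^{p-1})(1-s_2^{p-1})s_3.
\end{equation}

\begin{lemma}\label{values}
Let $g_1,\dots,g_n\in G$. Then $r_n(g_1,\dots,g_n)$ is a power of $\zeta$, and it is
trivial if some $g_i$ lies in $\Gamma^2G$. Moreover
$$r_{2p-1}(a,\dots,a,b,\dots,b,c)=\zeta,$$
where $a$ and $b$ each occur $p-1$ times. In particular $\zeta\in\Gamma^{2p-1}G$.
\end{lemma}

\begin{proof}
By Lemma \ref{rn}(1) and \eqref{power}, we have $r_n(g_1,\dots,g_n)=\zeta^k$ with
$$k=\sum_U(-1)^{n-|U|}\,\Phi\Big(\sum_{i\in U}\xi(g_i)\Big).$$
This is the iterated difference of $\Phi$ at the origin in the directions
$\xi(g_1),\dots,\xi(g_n)$. It vanishes if one of the directions is zero. For the displayed
arguments only the top monomial $s_1^{p-1}s_2^{p-1}s_3$ contributes, and
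$k=((p-1)!)^2=1$ in $\Fp$. The last statement follows from Lemma \ref{rn}(2).
\end{proof}

\begin{theorem}[Theorem \ref{A}]\label{A2}
The subgroup $H_p(G)$ is nontrivial and has index $p^2$ in $G$. The group $G$ has three
generators, nilpotency class $2p-1$ and derived length at most $4$.
\end{theorem}

\begin{proof}
Let $H=\xi^{-1}(0\times0\times\Fp)$, a subgroup of index $p^2$. By \eqref{power}, we have
$x^p\neq1$ if and only if $x\in H\setminus\operatorname{Ker}\xi$. Now
$\operatorname{Ker}\xi$ is a proper subgroup of $H$, and the complement of a proper
subgroup generates the whole group. Hence $H_p(G)=H\neq1$.

The group $M$ is abelian, and $P'''\subseteq\Gamma^8P=1$. So $G$ has derived length at most
$4$. Since $\Gamma^kF\subseteq1+\aug^k$, the subgroups $(\aug^{k-1}M)\rtimes\Gamma^kP$ form
a central series of $G$. The term with $k=2p$ is trivial, so $\Gamma^{2p}G=1$. On the other
hand $\Gamma^{2p-1}G\neq1$ by Lemma \ref{values}.
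\end{proof}

\section{Applications}

We now turn to the Lie rings of groups of exponent $p$. By Lemma \ref{rn}(1), every $r_n$
is a product of $p$-th powers. So, by Lemma \ref{rn}(2), the identity $\rho_n=0$ holds in
$L(K)$ whenever $K$ has exponent $p$. The case $n=p$ is classical (see \cite{VL}), and we
recall its proof.

\begin{lemma}\label{engel}
A Lie algebra over $\Fp$ which satisfies $\rho_p=0$ satisfies the Engel identity.
\end{lemma}

\begin{proof}
Send $x_i$ to $1+X_i$ in $\Fp\langle\langle X_1,\dots,X_p\rangle\rangle$, and work modulo
terms of degree greater than $p$. Then $r_p$ goes to $1+\rho_p(X_1,\dots,X_p)$, and $x_U^p$
goes to $1+(\sum_{i\in U}X_i)^p$. By Lemma \ref{rn}(1) and inclusion--exclusion,
$\rho_p(X_1,\dots,X_p)$ is the sum of the $p!$ products of $X_1,\dots,X_p$ in all orders.

Put $Y=X_1+\dots+X_{p-1}$. In characteristic $p$ we have
$$[X_p,Y,\dots,Y]=\sum_{i=0}^{p-1}Y^iX_pY^{p-1-i},$$
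and the multilinear part of the right side is the same sum. The free Lie algebra over $\Fp$
embeds in the free associative algebra. Hence, modulo $p$,
$$\rho_p=\sum_{\tau\in\Sigma_{p-1}}[X_p,X_{\tau(1)},\dots,X_{\tau(p-1)}].$$
Setting the first $p-1$ variables equal gives $(p-1)!$ times the Engel identity.
\end{proof}

\begin{theorem}[Theorem \ref{B}]\label{B2}
Let $p\geq5$. The identity $\rho_{2p-1}=0$ holds in $L(K)$ for every group $K$ of exponent
$p$. It is not a consequence of $px=0$ and the Engel identity.
\end{theorem}

\begin{proof}
The first statement was noted above. For the second we use $L(G)$, where $G$ is the group
of Section 4. By \eqref{power} and Lemma \ref{values}, all $p$-th powers lie in
$\Gamma^{2p-1}G$, and $\Gamma^2G$ has exponent $p$. So $pL(G)=0$.

Let $g_i\in\Gamma^{k_i}G$ for $1\leq i\leq p$. If some $k_i\geq2$, then
$r_p(g_1,\dots,g_p)=1$ by Lemma \ref{values}. If all $k_i=1$, then
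$r_p(g_1,\dots,g_p)\in\langle\zeta\rangle\subseteq\Gamma^{p+1}G$. In both cases $\rho_p$
vanishes on the classes of the $g_i$. Being multilinear, it vanishes on all of $L(G)$. By
Lemma \ref{engel}, $L(G)$ satisfies the Engel identity.

Finally, Lemmas \ref{rn} and \ref{values} show that the class of $\zeta$ in
$\Gamma^{2p-1}G/\Gamma^{2p}G$ is a value of $\rho_{2p-1}$. This class is nonzero because
$\Gamma^{2p}G=1$.
\end{proof}

Since $L(G)$ is generated by three elements of degree one, we also obtain the following.

\begin{corollary}
Let $p\geq5$ and $d\geq3$, and let $B(d,p)$ be the free group of exponent $p$ on $d$
generators. Let $\mathcal E(d,p)$ be the free Lie algebra over $\Fp$ on $d$ generators
subject to the Engel identity. Then the natural surjection
$\mathcal E(d,p)\to L(B(d,p))$ has a nonzero kernel in degree $2p-1$.
\end{corollary}

\begin{thebibliography}{Wa2}

\bibitem[Ch]{Ch} K.-T. Chen, \emph{Integration of paths, geometric invariants and a
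generalized Baker--Hausdorff formula}, Ann. of Math. 65 (1957), 163--178.

\bibitem[DR]{DR} J. Diehl and J. Reizenstein, \emph{Invariants of multidimensional time
series based on their iterated-integral signature}, Acta Appl. Math. 164 (2019), 83--122.

\bibitem[HV]{HV} G. Havas and M. Vaughan-Lee, \emph{On counterexamples to the Hughes
conjecture}, J. Algebra 322 (2009), 791--801.

\bibitem[Hi]{Hi} G. Higman, \emph{Some remarks on varieties of groups}, Quart. J. Math.
Oxford 10 (1959), 165--178.

\bibitem[HK]{HK} G. T. Hogan and W. P. Kappe, \emph{On the $H_p$-problem for finite
$p$-groups}, Proc. Amer. Math. Soc. 20 (1969), 450--454.

\bibitem[Hu1]{Hu1} D. R. Hughes, \emph{Partial difference sets}, Amer. J. Math. 78 (1956),
650--674.

\bibitem[Hu2]{Hu2} D. R. Hughes, \emph{A research problem in group theory}, Bull. Amer.
Math. Soc. 63 (1957), 209.

\bibitem[HT]{HT} D. R. Hughes and J. G. Thompson, \emph{The $H_p$-problem and the structure
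of $H_p$-groups}, Pacific J. Math. 9 (1959), 1097--1101.

\bibitem[Kh]{Kh} E. I. Khukhro, \emph{On a connection between Hughes' conjecture and
relations in finite groups of prime exponent}, Mat. Sb. 116 (1981), 253--264.

\bibitem[Ma]{Ma} I. D. Macdonald, \emph{Solution of the Hughes problem for finite
$p$-groups of class $2p-2$}, Proc. Amer. Math. Soc. 27 (1971), 39--42.

\bibitem[Re]{Re} R. Ree, \emph{Lie elements and an algebra associated with shuffles}, Ann.
of Math. 68 (1958), 210--220.

\bibitem[SS]{SS} E. G. Straus and G. Szekeres, \emph{On a problem of D. R. Hughes}, Proc.
Amer. Math. Soc. 9 (1958), 157--158.

\bibitem[VL]{VL} M. Vaughan-Lee, \emph{The Restricted Burnside Problem}, second edition,
Oxford University Press, 1993.

\bibitem[Wa1]{Wa1} G. E. Wall, \emph{On Hughes' $H_p$ problem}, Proc. Internat. Conf.
Theory of Groups (Canberra, 1965), Gordon and Breach, 1967, 357--362.

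\bibitem[Wa2]{Wa2} G. E. Wall, \emph{On the Lie ring of a group of prime exponent}, Proc.
Second Internat. Conf. Theory of Groups (Canberra, 1973), Lecture Notes in Math. 372,
Springer, 1974, 667--690.

\bibitem[Wu]{Wu} J. Wu, \emph{On combinatorial descriptions of homotopy groups of
$\Sigma K(\pi,1)$}, arXiv preprint, August 1995.

\end{thebibliography}

\end{document}
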